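\documentclass{article}

\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\title{$5$-EFX for Subadditive Chores in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\maketitle

\begin{abstract}
We ask how closely envy-freeness up to any item (EFX) can be approximated when indivisible chores have subadditive costs. Christoforidis \cite{Chr26} proved that no factor below $2$ can be guaranteed, even for binary XOS costs. Our main theorem is that a $5$-EFX allocation exists for any number of agents with monotone subadditive costs, and that one can be found in polynomial time with value queries. The optimal factors for XOS and subadditive chores therefore lie between $2$ and $5$.

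We also strengthen the impossibility theorem. For every $k\ge1$ and $\varepsilon>0$, factors below $2$ remain unattainable for binary XOS costs even if envy is measured after removing any $k$ chores and $(1-\varepsilon)n$ chores may be left unallocated. The number of unallocated chores is asymptotically optimal.
\end{abstract}

\section{Introduction}

Indivisible chores cannot always be divided without envy, so fair division relies on relaxations of envy-freeness. A prominent one is envy-freeness up to any item (EFX): whichever chore an agent drops from her bundle, what remains should cost her no more than any other bundle would. An allocation is $\alpha$-EFX if this holds up to a factor of $\alpha$.

The attainable values of $\alpha$ depend on the cost functions. For general monotone costs, no finite factor can be guaranteed \cite{CS24}. For additive costs, exact EFX can fail \cite{HT26}, but a $2$-EFX allocation always exists \cite{GM26}. The submodular, XOS and subadditive classes lie between these extremes. Christoforidis \cite{Chr26} gave a binary XOS instance with $255$ agents and $764$ chores that has no $\alpha$-EFX allocation for $\alpha<2$. For subadditive costs, the factor $2$ is attainable with three agents, and also when all agents agree on the order of the $n-1$ costliest chores \cite{AADM24}. These results leave open how far the lower bound can be raised when there are many agents with unrelated costs.

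We show that it cannot be raised above $5$, and we attain this factor with an efficient algorithm. We also show that the lower bound of $2$ survives two standard ways of weakening EFX, even when both are applied together.

\subsection{Our Contributions}

Our main result, Theorem~\ref{thm:main}, applies to every instance with monotone subadditive costs. It gives an allocation in which each agent either receives at most one chore or finds her whole bundle at most $5$ times as costly as any other bundle. Such an allocation is $5$-EFX. The algorithm is deterministic and runs in polynomial time in the value-oracle model. We are not aware of a published constant bound for arbitrarily many agents, even for submodular costs and without regard to running time. We do not determine the optimal constant. In particular, whether $2$-EFX allocations always exist for subadditive costs remains open.

Our second result, Theorem~\ref{thm:robust}, extends the lower bound of \cite{Chr26} to envy-freeness up to any $k$ chores, and to partial allocations that discard up to $(1-\varepsilon)n$ chores. The costs have binary marginals, and for such costs discarding $n-1$ chores suffices for exact envy-freeness \cite{TWYZ25}. Unlike the instance of \cite{Chr26}, ours are obtained at random and are not explicit.

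\subsection{Related Work}

\paragraph{EFX for goods.}
The notion is due to Caragiannis et al.\ \cite{CKM19}. Plaut and Roughgarden \cite{PR20} proved that subadditive valuations always admit a $1/2$-EFX allocation. Exact EFX allocations are now known not to exist in general, even for submodular valuations \cite{AMM26,MS26}.

\paragraph{EFX for chores.}
For additive costs, Zhou and Wu \cite{ZW24} obtained the factor $O(n^2)$. Garg, Murhekar and Qin \cite{GMQ25} proved that $4$-EFX allocations exist, and Garg and Murhekar \cite{GM26} lowered the factor to $2$. Qin et al.\ \cite{QFL26} and Murhekar \cite{Mur26} compute $(3+\varepsilon)$-EFX allocations in polynomial time. The constant-factor results bound the cost of another agent's bundle from below by adding up prices of its chores, a step that fails for subadditive costs. For binary marginals, Tao et al.\ \cite{TWYZ25} obtained $2$-EFX for submodular costs, and Lin et al.\ \cite{LLTZ26} showed that exact EFX can fail for XOS costs.

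\paragraph{Techniques.}
We use the top-trading envy cycles of Bhaskar, Sricharan and Vaish \cite{BSV21}, which were applied to approximate EFX in \cite{CS24,AADM24}. The exchange that ends our algorithm is the chore swap of \cite{GMQ25,GM26}. Matching chores to slots of decreasing size follows Shmoys and Tardos \cite{ST93}, and the deletion of overdemanded sets in Section~\ref{sec:trim} adapts the auction of Demange, Gale and Sotomayor \cite{DGS86}. Our potential is similar in spirit to the capped prices of \cite{GMQ25,QFL26}, although it involves only $n$ chores at a time. Section~\ref{sec:robust} generalizes the cost functions of \cite{LLTZ26} and the expansion argument of \cite{Chr26}.

\section{Preliminaries}

An instance consists of agents $N=\{1,\dots,n\}$, a set $M$ of $m$ chores, and cost functions $c_i:2^M\to\mathbb R_{\ge0}$. All cost functions are monotone and satisfy $c_i(\emptyset)=0$. We abbreviate $c_i(\{e\})$ to $c_i(e)$. A cost function $c$ is \emph{subadditive} if $c(S\cup T)\le c(S)+c(T)$ for all $S,T$. It is \emph{XOS} if it is a maximum of finitely many nonnegative additive functions. Submodular and XOS cost functions are subadditive. We say that $c$ has \emph{binary marginals}, or is \emph{binary}, if adding a chore always increases it by $0$ or $1$. A \emph{value query} returns $c_i(S)$ for a given $i$ and $S$.

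A \emph{partial allocation} is a tuple $X=(X_1,\dots,X_n)$ of disjoint subsets of $M$. It is an \emph{allocation} if these subsets cover $M$. For $\alpha\ge1$ and an integer $k\ge1$, we call $X$ \emph{$\alpha$-EF$k$X} if
\[
c_i(X_i\setminus D)\le\alpha\,c_i(X_j)
\qquad\text{for all }i,j\in N\text{ and all }D\subseteq X_i\text{ with }|D|=k.
\]
For $k=1$ this is \emph{$\alpha$-EFX}.

\paragraph{Bipartite matchings.}
We use the following standard facts, each of which is constructive in polynomial time. Here $\Gamma(Q)$ is the neighborhood of a set $Q$ of left vertices.
\begin{itemize}
\item[(M1)] A set of left vertices that no matching covers has a subset $Q$ with $|\Gamma(Q)|<|Q|$ (Hall's theorem).
\item[(M2)] The vertices covered by any given matching are all covered by some maximum matching.
\item[(M3)] Fix a maximum matching and a set $I$ of unmatched left vertices. Let $Q\supseteq I$ consist of the left vertices reachable from $I$ by alternating paths. Then $\Gamma(Q)$ is matched bijectively to $Q\setminus I$. If $|I|=1$, then every proper subset of $Q$ is covered by some matching, obtained by switching along an alternating path.
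\item[(M4)] If one matching covers a set of left vertices and another covers a set of right vertices, then some matching covers both sets \cite{MD58}.
\end{itemize}

\section{Main Approximation Result}
\label{sec:main}

\begin{restatable}{theorem}{mainthm}
\label{thm:main}
Every instance with monotone subadditive costs has an allocation $X$ such that
\[
c_i(X_i)\le 5\,c_i(X_j)\qquad\text{for all }i,j\in N\text{ with }|X_i|\ge2.
\]
In particular, $X$ is $5$-EFX. If all costs are integers of at most $L$ bits, then $X$ can be computed with value queries in time polynomial in $n$, $m$ and $L$.
\end{restatable}

If $m\le n$, we give each agent at most one chore, so let $m>n$. We also assume that every chore has positive cost for every agent, and remove this assumption at the end of the section.

\paragraph{Proof overview.}
We choose $n$ chores, called anchors, and grow a pile around each of them. The remaining chores form a pool. By trading piles along a cycle, we can give some agent a pile that she finds cheap, and she can then add a chore to it. The difficulty is that every chore in the pool may cost her far more than the other piles do. In that case we raise her threshold on credit: each pile that she finds too cheap is promised one more chore from the pool. The pool only shrinks, so a single chore honors all outstanding promises on a pile. We measure chore costs in powers of two, and the chores that an agent receives to honor promises form a geometric series.

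We stop once the pool can be distributed using one slot per agent and per power of two. If this is impossible, Hall's theorem gives an obstructing set of chores. We show that this set either allows another round of trading or yields anchors of higher potential. In the latter case we start again from the new anchors.

\subsection{The main combinatorial tool}

We begin by defining the states of the algorithm and stating the lemma that guarantees progress. We then show how a final state yields the allocation. The lemma is proved in Sections~\ref{sec:trim}--\ref{sec:find}.

\paragraph{Levels and floors.}
The \emph{level} of chore $e$ for agent $i$ is $\ell_i(e)=\lceil\log_2c_i(e)\rceil$, so that
\[
2^{\ell_i(e)-1}<c_i(e)\le2^{\ell_i(e)}.
\]
Her \emph{floor} in a set $S\subseteq M$ is $f_i(S)=\min_{e\in S}\ell_i(e)$, with $f_i(\emptyset)=\infty$. The \emph{floor graph} of $S$ joins each agent $i$ to the chores $e\in S$ with $\ell_i(e)=f_i(S)$. We write $\Gamma_S(Q)$ for the neighborhood of $Q\subseteq N$ in this graph, and say that $S$ \emph{supports} $Q$ if some matching of the graph covers $Q$. Deleting $\Gamma_S(Q)$ from a nonempty set $S$ raises the floor of every agent in $Q$ by at least one.

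\paragraph{Anchors.}
An \emph{anchor system} is a triple $(u,R,H)$ with $u\in\mathbb Z^n$, $H\subsetneq R\subseteq M$ and $|R|=n$, such that
\[
f_i(R)\ge u_i\quad\text{and}\quad f_i(H)\ge u_i+1\qquad\text{for all }i\in N.
\]
The chores in $R$ are the \emph{anchors}. The \emph{potential} of the system is
\[
\Phi=\sum_{i\in N}u_i+|H|.
\]
If a construction yields such a triple with $H=R$, we replace it by the anchor system $(u+\mathbf 1,R,\emptyset)$, which has the same potential.

\paragraph{States.}
Fix an anchor system. A \emph{state} partitions $M$ into \emph{piles} $B_1,\dots,B_n$, \emph{hands} $Z_1,\dots,Z_n$ and a \emph{pool} $U$. Agent $i$ holds the pile $B_i$, which contains exactly one anchor, denoted by $r_i$. Her hand contains chores that she will add to a pile later. Every agent is marked \emph{settled} or \emph{unsettled}, and a set $W$ of settled agents is marked \emph{waiting}. Finally, agent $i$ has a \emph{threshold} $\theta_i>0$. Her \emph{height} $h_i\in\mathbb Z$ and her \emph{budget} $\beta_i$ are defined by
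\[
2^{h_i-1}\le\theta_i<2^{h_i},
\qquad
\beta_i=2^{\min\{f_i(U),\,h_i+1\}}.
\]
A state must satisfy the following conditions.
\begin{itemize}
\item[(S1)] $\theta_i\ge\min_jc_i(B_j)$ for every agent $i$.
\item[(S2)] If $i$ is settled, then $Z_i=\emptyset$, $c_i(r_i)\le\theta_i$ and $c_i(B_i)\le\theta_i+\beta_i$. If $i$ is unsettled, then $B_i=\{r_i\}$ and $c_i(Z_i)\le\beta_i$.
\item[(S3)] If $c_i(B_j)<\theta_i$ for some $i,j$, then $j\in W$ and $c_i(e)\ge\theta_i$ for all $e\in U$.
\item[(S4)] $U$ supports $W$, and $f_j(U)\le h_j$ for all $j\in W$.
\end{itemize}
Condition (S3) says that giving one pool chore to each waiting agent would bring all piles up to all thresholds. Condition (S4) says that suitable chores are available. Since every pile contains an anchor, (S1) gives $\theta_i>2^{u_i-1}$, and hence
\begin{equation}\label{eq:hu}
h_i\ge u_i\qquad\text{for all }i\in N.
\end{equation}

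In the \emph{initial state}, the piles are the single anchors, $U=M\setminus R$, all agents are unsettled with empty hands, and $\theta_i=\min_{r\in R}c_i(r)$. Conditions (S1)--(S4) hold with $W=\emptyset$. The \emph{size} of a state is $2|U|+\sum_i|Z_i|$.

Agent $i$ has a \emph{slot} $(i,t)$ for each integer $t$ with $f_i(U)\le t\le h_i$. This slot can take one chore $e\in U$ with $\ell_i(e)\le t$. We say that the pool \emph{fits} if all of its chores can be matched to distinct slots. An empty pool fits.

\begin{lemma}[Progress]
\label{lem:progress}
Given an anchor system and a state whose pool does not fit, one can find in polynomial time either an anchor system of larger potential or a state of smaller size for the same anchor system.
\end{lemma}

\begin{proposition}
\label{prop:finish}
Given a state whose pool fits, one can find in polynomial time an allocation with nonempty bundles that satisfies the inequality of Theorem~\ref{thm:main}.
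\end{proposition}

\begin{proof}
One matching between chores and slots covers $U$. By (S4), another covers the slots $(j,f_j(U))$ with $j\in W$. Take a matching that does both, by (M4), and let $T_i$ be the set of chores in the slots of agent $i$. We claim that
\begin{equation}\label{eq:four}
\beta_i+c_i(T_i)\le2^{h_i+1}\le4\theta_i.
\end{equation}
If $f_i(U)>h_i$, then $T_i=\emptyset$ and $\beta_i=2^{h_i+1}$. Otherwise, subadditivity bounds the left-hand side by $2^{f_i(U)}+\sum_{t=f_i(U)}^{h_i}2^t=2^{h_i+1}$.

\textbf{Settled agents.} Each settled agent $i$ adds $T_i$ to her pile. By (S2) and \eqref{eq:four}, the pile then costs her at most $5\theta_i$. Every waiting agent has added a pool chore, so by (S3) every pile now costs every agent $i$ at least $\theta_i$. Thus no settled agent envies any pile by a factor of more than $5$.

\textbf{Unsettled agents.} Process the unsettled agents in any order. On her turn, agent $i$ holds a single anchor. She exchanges it for the pile that she currently finds cheapest, possibly her own, and adds $Z_i\cup T_i$ to that pile. Let $\mu\ge\theta_i$ be her cost for the pile before this addition. By (S2) and \eqref{eq:four}, her new pile costs her at most $\mu+4\theta_i\le5\mu$, while every pile costs her at least $\mu$. Any other agent involved in the exchange receives a single anchor. In particular, all unsettled agents who have not had their turn still hold single anchors.

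At the end, the piles cover $M$. An agent with at least two chores still holds the pile for which we proved her bound. That pile is unchanged, and the other piles have only grown, so the bound remains valid.
\end{proof}

\subsection{Trimming the pool}
\label{sec:trim}

Fix a state. Before a group $A$ of agents can trade, we need a distinct floor chore for each of them. We obtain these by handing out overdemanded chores, taking care that no waiting agent outside $A$ is left without a chore.

For $\emptyset\ne A\subseteq N$, call a nonempty set $K\subseteq U$ \emph{good for $A$} if it supports
\[
A\cup\{i\in W:f_i(K)=f_i(U)\}.
\]
A set that is good for $A$ is good for every nonempty subset of $A$.

\begin{lemma}[Trimming]
\label{lem:trim}
Suppose that some set is good for $A$. Then there is a good set $K_A$ that contains every set good for $A$. Moreover, $U\setminus K_A$ can be partitioned into sets $(E_i)_{i\in A\cup W}$, possibly empty, with the following properties.
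\begin{itemize}
\item[(a)] If $i\in A$, the chores of $E_i$ have distinct levels for $i$, all in the interval $[f_i(U),f_i(K_A))$.
\item[(b)] If $i\in W\setminus A$ and $f_i(K_A)=f_i(U)$, then $E_i=\emptyset$. If $i\in W\setminus A$ and $f_i(K_A)>f_i(U)$, then $E_i$ is a single chore of level $f_i(U)$.
\end{itemize}
All these sets can be computed in polynomial time.
\end{lemma}

\begin{proof}
Write $V(K)=\{i\in W\setminus A:f_i(K)=f_i(U)\}$. Start with $K=U$ and all $E_i$ empty. We maintain that $K$ contains every good set and supports $V(K)$. Initially this holds by (S4). Since a good set exists, $K$ stays nonempty.

Suppose that $K$ is not good. In its floor graph, restricted to the agents in $A\cup V(K)$, take a maximum matching that covers $V(K)$, by (M2). Some agent $i_0\in A$ is unmatched. Let $Q$ be the set of agents reachable from $i_0$ as in (M3), and let $C=\Gamma_K(Q)$. Then $C$ is nonempty and $|C|=|Q|-1$.

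We claim that every good set $K'$ is disjoint from $C$. Let $Q'=\{i\in Q:f_i(K')=f_i(K)\}$. Then $Q'\subseteq A\cup V(K')$, so $K'$ supports $Q'$, which gives $|C\cap K'|\ge|Q'|$. In the floor graph of $K$, the agents of $Q\setminus Q'$ have no neighbor in $K'$. Therefore
\[
|\Gamma_K(Q\setminus Q')|\le|C|-|Q'|<|Q\setminus Q'|.
\]
By (M3), this is impossible if $Q\setminus Q'$ is a proper subset of $Q$. Hence $Q'=\emptyset$, and so $C\cap K'=\emptyset$.

Move each chore of $C$ from $K$ to the set $E_i$ of its matching partner $i$. The floor of every agent in $Q$ rises. The agents in $V(K)\setminus Q$ keep their partners, and hence their floors. Both invariants are thus preserved. Repeat until $K$ is good, and call the result $K_A$.

An agent only receives a chore at her current floor, and her floor then rises. This gives (a). The floor of an agent in $W\setminus A$ first rises exactly when she receives a chore, and she takes no further part after that. This gives (b).
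\end{proof}

\subsection{A round of trading}
\label{sec:round}

For a nonempty set $K\subseteq U$, define the tentative thresholds
\[
\theta_i(K)=\max\{\theta_i,\,2^{f_i(K)-1}\}.
\]
The \emph{pile graph} of $K$ joins agent $i$ to each pile $B$ with $c_i(B)\le\theta_i(K)$. We call these edges \emph{light}. It also joins each settled agent to her own pile. By (S1), every agent has a light edge. Enlarging $K$ can only remove edges.

A \emph{witness} is a pair $(A,K)$ such that $A$ is nonempty, $K$ is good for $A$, and $A$ has at most $|A|$ neighbors in the pile graph of $K$.

\begin{lemma}[Trading]
\label{lem:round}
Given a witness, one can find in polynomial time a state of smaller size.
\end{lemma}

\begin{proof}
\textbf{Choosing the traders.} Replace $K$ by $K_A\supseteq K$. The pair remains a witness. Suppose that no matching of the pile graph covers $A$. By (M1), some subset of $A$ has fewer neighbors than members, and it has at least two members because every agent has an edge. Deleting one member gives a nonempty set $A'\subsetneq A$ with at most $|A'|$ neighbors. Then $(A',K)$ is a witness, and we repeat with it.

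We may therefore assume that $K=K_A$ and that $A$ has a perfect matching to the set $\mathcal B$ of its neighboring piles. We may also assume that this matching uses a light edge. If it does not, every agent in $A$ is matched to her own pile. Let each of them point to the holder of one of her light piles, who is also in $A$, and change the matching along a directed cycle. Fix an agent $s\in A$ who is matched by a light edge.

\textbf{The new state.} Take the sets $E_i$ from Lemma~\ref{lem:trim}, put $E_i=\emptyset$ for $i\notin A\cup W$, and perform the following steps.
\begin{enumerate}
\item Each $i\in A$ raises her threshold to $\theta_i(K)$. Her new height is at least $f_i(K)$.
\item Each $i\in A$ takes her matched pile, adds her hand to it, and becomes settled. Call an agent outside $A$ \emph{displaced} if her pile was in $\mathcal B$. Since $|\mathcal B|=|A|$, the number of displaced agents equals the number of piles outside $\mathcal B$ that were held by $A$. These piles belonged to unsettled agents, so they are single anchors. Each displaced agent receives one of them and is marked unsettled.
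\item Each agent $i$ adds $E_i$ to her pile if she is settled, and to her hand otherwise. The pool becomes $K$. The waiting agents are now the members of $A$, together with those $i\in W\setminus A$ who are not displaced and have $E_i=\emptyset$.
\item If $K$ is the entire old pool and the hand of $s$ was empty before the round, take a matching of the floor graph of $K$ that covers the waiting agents. Agent $s$ moves her partner from the pool to her pile and stops waiting.
\item Each agent $i$ replaces $\theta_i$ by $\max\{\theta_i,\min_jc_i(B_j)\}$.
\end{enumerate}
No step increases the size. It decreases in Step~3 if $K$ is smaller than the old pool, and in Step~2 if $s$ had a nonempty hand. In the remaining case it decreases in Step~4.

Step~5 ensures (S1). It preserves the other conditions, because an agent whose threshold rises in this step finds no pile below her threshold. We check those conditions for Steps~1--4. Below, $U$ and $W$ denote the old pool and the old waiting set, while $\theta_i$ and $h_i$ denote the values after Step~1.

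\textbf{Condition (S2).} Budgets do not decrease when thresholds rise or the pool shrinks. An agent who takes a light pile in Step~2 has cost at most $\theta_i$ for it and for its anchor, and her hand costs at most $\beta_i$. Every other agent in $A$ was settled and keeps her pile. A displaced agent holds a single anchor and keeps her hand. So (S2) holds after Step~2.

For Step~3, suppose that $E_i\ne\emptyset$, and let $t$ be the largest level in $E_i$ for agent $i$. Lemma~\ref{lem:trim} gives $t<f_i(K)$. We also have $t\le h_i$, by Step~1 if $i\in A$, and by (S4) if $i\in W\setminus A$. The budget before Step~3 is at most $2^{f_i(U)}$, and
\[
2^{f_i(U)}+c_i(E_i)\le2^{f_i(U)}+\sum_{t'=f_i(U)}^{t}2^{t'}=2^{t+1}\le2^{\min\{f_i(K),\,h_i+1\}}.
\]
Thus the increase in her budget pays for $E_i$.

If Step~4 is performed, the pile of $s$ is unchanged from the start of the round and costs her at most $\theta_s$. She adds a chore of cost at most $2^{f_s(K)}$. This equals her budget, since $f_s(K)\le h_s$.

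\textbf{Condition (S3).} Suppose that a pile $B$, as it stood before the round, has $c_i(B)<\theta_i$. If Step~1 strictly raised $\theta_i$, then $B\in\mathcal B$, so its new holder is waiting after Step~3. Also, every chore in $K$ costs $i$ more than $2^{f_i(K)-1}=\theta_i$, as required.

Otherwise, the old condition (S3) shows that every chore in $U$ costs $i$ at least $\theta_i$, and that $B$ was held by some $j\in W$. If $B\in\mathcal B$, its new holder is again waiting. If $B\notin\mathcal B$, then $j\notin A$ because $j$ was settled, and $j$ keeps $B$. Either she is still waiting, or she adds a chore of $U$ to $B$, which brings its cost for $i$ to at least $\theta_i$. So (S3) holds after Step~3. In Step~4, agent $s$ likewise stops waiting only after adding a pool chore to her pile.

\textbf{Condition (S4).} After Step~3, all waiting agents are settled. Those outside $A$ have kept their floors, by Lemma~\ref{lem:trim}(b). Since $K$ is good for $A$, it supports the new waiting set. The inequality $f_j(K)\le h_j$ holds by Step~1 for $j\in A$, and by the old condition (S4) for the other waiting agents. In Step~4, the agents who remain waiting keep their partners, and hence their floors.
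\end{proof}

\subsection{Finding a witness or better anchors}
\label{sec:find}

\begin{lemma}[Dichotomy]
\label{lem:find}
If the pool does not fit, one can find in polynomial time either a witness or an anchor system of potential larger than $\Phi$.
\end{lemma}

\begin{proof}
For $Y\subseteq U$, agent $i$ has exactly
\[
d_i(Y)=\max\{0,\,h_i+1-f_i(Y)\}
\]
slots that can take some chore of $Y$. By (M1), there is a set $Y\subseteq U$ with
\begin{equation}\label{eq:hall}
|Y|>\sum_{i\in N}d_i(Y).
\end{equation}
Let $O=\{i:f_i(Y)\le h_i\}$. We may assume that $Y$ supports $O$. Otherwise some $Q\subseteq O$ has $|\Gamma_Y(Q)|<|Q|$. Deleting $\Gamma_Y(Q)$ from $Y$ lowers the right-hand side of \eqref{eq:hall} by at least $|Q|$, so we can repeat with this smaller set.

Write $d_i=d_i(Y)$ and $b=n-|H|\ge1$. By definition,
\begin{equation}\label{eq:floor}
f_i(Y)\ge h_i+1-d_i\qquad\text{for all }i\in N.
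\end{equation}

\textbf{Small obstructions.} Suppose that $|Y|\le b$. Put $u_i'=u_i-d_i$ and $H'=H\cup Y$, and extend $H'$ to a set $R'$ of $n$ chores using $R\setminus H$. By \eqref{eq:hu} and \eqref{eq:floor}, we have $f_i(R')\ge u_i'$ and $f_i(H')\ge u'_i+1$. The resulting anchor system has potential $\Phi-\sum_id_i+|Y|>\Phi$. From now on we assume that $|Y|>b$, so that $|Y\cup H|>n$.

\textbf{A first candidate for a witness.} Let $P=\{i:h_i=u_i\}$. Partition $P$ into $P\cap O$ and the sets
\[
P_1=\{i\in P:f_i(Y)=h_i+1\},\qquad P_2=\{i\in P:f_i(Y)\ge h_i+2\}.
\]
In the floor graph of $Y$, restricted to the agents in $O\cup P_1$, take a maximum matching that covers $O$. Let $A$ be the set of matched agents in $P$. Thus $P\cap O\subseteq A$.

We claim that $(A,Y)$ is a witness if $|A|\ge b$. A waiting agent with $f_i(Y)=f_i(U)$ belongs to $O$ by (S4), so $Y$ is good for $A$. For $i\in A$ we have $\theta_i<2^{u_i}$ and $f_i(Y)\le u_i+1$, and hence $\theta_i(Y)\le2^{u_i}$. Every anchor in $H$ costs $i$ more than $2^{u_i}$. A pile containing such an anchor is therefore not light for $i$, and by (S2) she does not hold it if she is settled. So all neighbors of $A$ are among the other $b$ piles, which proves the claim. From now on we assume that $|A|<b$.

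\textbf{Gaining potential from the unmatched agents.} Apply (M3) with $I=P_1\setminus A$, which may be empty, to obtain a set $Q\subseteq O\cup P_1$. Let $S=Y\setminus\Gamma_Y(Q)$. Then
\begin{equation}\label{eq:sizeS}
|S|=|Y|-|Q|+|P_1\setminus A|.
\end{equation}
Define $v_i=h_i-d_i+1$ for $i\in Q\cup P_2$, and $v_i=h_i-d_i$ for all other agents. Then
\begin{equation}\label{eq:v}
f_i(Y)\ge v_i\quad\text{and}\quad f_i(S)\ge v_i+1\qquad\text{for all }i\in N.
\end{equation}
Both inequalities follow from \eqref{eq:floor}. For the second, we also use that the floors of the agents in $Q$ rise when we pass to $S$, and that $f_i(Y)\ge h_i+2=v_i+1$ for $i\in P_2$. The sets $Q$ and $P_2$ are disjoint, so \eqref{eq:hall} and \eqref{eq:sizeS} give
\[
\sum_iv_i+|S|>\sum_ih_i+|P_1\setminus A|+|P_2|=\sum_ih_i+|P|-|A|.
\]
Now let $u_i'=\min\{v_i,u_i+1\}$. If $i\in P$, then $v_i\le u_i+1$ and so $u_i'=v_i$. If $i\notin P$, then $h_i\ge u_i+1$ by \eqref{eq:hu}. In this case we also have $v_i\le h_i$, because $i\in Q$ forces $i\in O$ and hence $d_i\ge1$. Thus $v_i-u_i'\le h_i-u_i-1$ for $i\notin P$. Subtracting these losses yields
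\begin{equation}\label{eq:gain}
\sum_iu_i'+|S|>\sum_iu_i+(n-|P|)+|P|-|A|>\sum_iu_i+n-b=\Phi.
\end{equation}
If $|S|<n$, choose $R'$ with $S\subseteq R'\subseteq Y\cup H$ and $|R'|=n$. By \eqref{eq:v} and $f_i(H)\ge u_i+1\ge u_i'$, the triple $(u',R',S)$ is an anchor system. Its potential exceeds $\Phi$ by \eqref{eq:gain}.

\textbf{Large obstructions.} In the remaining case, \eqref{eq:v} and \eqref{eq:gain} show that $S\subseteq U$ satisfies
\begin{equation}\label{eq:large}
|S|\ge n\qquad\text{and}\qquad\sum_i\bigl(f_i(S)-1\bigr)+|S|>\Phi.
\end{equation}
If $S$ supports $N$, then $(N,S)$ is a witness, as there are only $n$ piles. Otherwise, take $J\subseteq N$ with $|\Gamma_S(J)|<|J|$, and let $S'=S\setminus\Gamma_S(J)$, a proper subset of $S$. Put $w_i=f_i(S)$ for $i\in J$, and $w_i=f_i(S)-1$ otherwise. Then
\[
f_i(S)\ge w_i,\qquad f_i(S')\ge w_i+1,\qquad\sum_iw_i+|S'|>\Phi.
\]
If $|S'|<n$, any $n$-element set $R'$ with $S'\subseteq R'\subseteq S$ gives an anchor system $(w,R',S')$ of potential larger than $\Phi$. If $|S'|\ge n$, then $S'$ also satisfies \eqref{eq:large}, and we repeat this paragraph with $S'$ in place of $S$. This happens at most $m$ times.
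\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
Apply Lemma~\ref{lem:find}. If it returns a witness, apply Lemma~\ref{lem:round}.
\end{proof}

We can now assemble the algorithm.

\mainthm*

\begin{proof}
Recall that $m>n$, and suppose first that all chores have positive costs. Let all levels lie in the interval $[\lambda,\Lambda]$. Choose any set $R$ of $n$ chores, and put $u_i=f_i(R)$ and $H=\emptyset$. Start from the initial state and apply Lemma~\ref{lem:progress} as long as the pool does not fit. Whenever a new anchor system is returned, restart from its initial state.

The potential is an integer. It starts at no less than $n\lambda$ and is always less than $n(\Lambda+1)$, so at most $n(\Lambda-\lambda+1)$ anchor systems are used. For each of them, the size of the state starts below $2m$ and decreases in every round. We therefore reach a state whose pool fits, and Proposition~\ref{prop:finish} gives the allocation. Its bundles are nonempty.

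For general costs and $\eta>0$, define $c_i^\eta(S)=c_i(S)+\eta$ for nonempty $S$, and $c_i^\eta(\emptyset)=0$. These functions are monotone and subadditive, and every chore has positive cost. The allocation obtained for them satisfies
\[
c_i(X_i)\le5\,c_i(X_j)+4\eta\qquad\text{for all }i,j\in N\text{ with }|X_i|\ge2.
\]
There are finitely many allocations, so one of them satisfies this for arbitrarily small $\eta$. This proves existence.

If the costs are integers, a single run with $\eta=1/5$ suffices, since an additive error of $4/5$ between integers can be dropped. In this run $\Lambda-\lambda=O(L)$, and each threshold is either the cost of a set or a power of two with exponent $O(L)$ in absolute value. The total running time is polynomial in $n$, $m$ and $L$.
\end{proof}

\section{A Stronger Impossibility Result}
\label{sec:robust}

We now return to the lower bound. In the instance of \cite{Chr26}, each agent splits the chores into two classes and pays for the class that occurs most often in her bundle. We use $k+1$ classes and choose them at random. The expansion property that we need then follows from a union bound.

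\begin{theorem}
\label{thm:robust}
Fix an integer $k\ge1$ and a real $0<\varepsilon<1$. For every sufficiently large $n$, there is an instance with $n$ agents, $(k+2)n-1$ chores and binary XOS costs with the following property. No partial allocation that leaves at most $(1-\varepsilon)n$ chores unallocated is $\alpha$-EF$k$X for any $1\le\alpha<2$.
\end{theorem}

\begin{proof}
Let $q=k+1$ and $m=(q+1)n-1$. Each agent $i$ gives each chore one of $q$ colors, independently and uniformly at random. Let $c_i(S)$ be the size of the largest color class in $S$ under her coloring. This function is a maximum of $q$ additive functions and has binary marginals.

Call a set \emph{small} if it has at most $q$ chores, and \emph{large} otherwise. A set is \emph{rainbow for $i$} if no two of its chores have the same color for $i$. A small set is rainbow for $i$ with probability at least $p=q!/q^q$. Put $\delta=\varepsilon/(4q^2)$, and fix a positive integer $s$ with $(1-p)^s\le\delta/2$.

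\textbf{Expansion.} For large $n$, the colorings can be chosen so that:
\begin{itemize}
\item[(i)] every small set is rainbow for at least $pn/2$ agents;
\item[(ii)] for any $s$ pairwise disjoint small sets, at most $\delta n$ agents find none of them rainbow.
\end{itemize}
Indeed, the agents color independently, and each agent colors disjoint sets independently. By Hoeffding's inequality, (i) fails for a given set with probability at most $e^{-p^2n/2}$, and (ii) fails for a given tuple with probability at most $e^{-\delta^2n/2}$. There are at most $(m+1)^q$ small sets and at most $(m+1)^{qs}$ tuples. Both counts are polynomial in $n$, so a union bound applies.

Fix such colorings, and suppose that a partial allocation $X$ is $\alpha$-EF$k$X for some $\alpha<2$.

\textbf{Few bundles are large.} A large bundle $X_i$ has at least $k+2$ chores, and two of them have the same color for $i$. After removing $k$ other chores, her cost is still at least $2$. Hence no bundle is rainbow for $i$, since a rainbow bundle would cost her at most $1$.

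Because $m<(q+1)n$, some bundle is small. By (i), it is rainbow for at least $pn/2$ agents, and all of these agents hold small bundles. For large $n$ there are thus at least $s$ small bundles. By (ii), at most $\delta n$ agents hold large bundles.

\textbf{Large bundles have bounded size.} A small bundle costs any agent at most $q$. A large bundle $X_i$ costs $i$ at least $(|X_i|-k)/q$ after the removal of $k$ chores. Hence $(|X_i|-k)/q<2q$, and so $|X_i|<q+2q^2$.

It follows that $X$ allocates at most $qn+2q^2\delta n=qn+\varepsilon n/2$ chores. It therefore leaves at least $(1-\varepsilon/2)n-1$ chores unallocated, which exceeds $(1-\varepsilon)n$ once $n>2/\varepsilon$.
\end{proof}

Both constants in Theorem~\ref{thm:robust} are optimal for these instances. Every chore costs $1$, so giving one chore to each agent and completing the allocation by top-trading envy cycles yields $2$-EFX \cite{AADM24}. Moreover, every instance with binary marginals has an envy-free partial allocation that leaves at most $n-1$ chores unallocated \cite{TWYZ25}.

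\paragraph{AI Disclosure.}
The results and the text of this paper were produced by Claude, an AI model developed by Anthropic. The proofs have not been formalized in a proof assistant.

\end{document}
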